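\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\ra{\rightarrow}
\def\ch{\mathrm{ch}}
\def\rk{\mathop{\mathrm{rk}}}

\begin{document}

\title{Fano fourfolds of degree ten and their spaces of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conics and the twisted cubics on a general Fano fourfold of degree ten
give rise to holomorphic symplectic manifolds. We prove that rational curves
of higher degree behave differently. The space of rational curves of degree
$e$ always carries a two-form of corank one, but it is not uniruled for
$e\ge 4$, and it is of general type for every $e\ge 5$. In the proof, the
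two-form replaces the study of the singularities of the space of stable maps.
\end{abstract}

\maketitle

\section{Introduction}

Fano fourfolds of degree ten and index two, also called Gushel--Mukai
fourfolds, share with cubic fourfolds the property that $h^{3,1}=1$. Their
families of curves therefore carry a natural holomorphic two-form
\cite{djs1,km}. For cubic fourfolds, the lines and the twisted cubics lead in
this way to irreducible symplectic manifolds \cite{bd,llss}. For a general
fourfold $Z$ of degree ten, Iliev and Manivel \cite{im} showed that the
conics move in pencils, and that these pencils are parametrized by one of
O'Grady's double EPW sextics \cite{og}. Feyzbakhsh, Guo, Liu and Zhang
\cite{fglz} later identified the maximal rationally connected quotient of the
space of twisted cubics with a symplectic sixfold, the double EPW cube.

The goal of this paper is to decide whether the series continues. The rational
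curves of degree $e\ge 2$ on $Z$ form an irreducible variety $R_e$ of dimension
$2e+1$ (Proposition \ref{irr}). We show that its two-form $\sigma$ has rank
$2e$ for every $e$ (Theorem \ref{rank}). Near a general point, $R_e$ is thus
fibered in curves over a symplectic manifold of dimension $2e$, just as for
$e=2$ and $e=3$.

Our main result is that this never globalizes to a fibration in rational curves
again: {\it the variety $R_e$ is not uniruled for $e\ge 4$, and it is of
general type for $e\ge 5$} (Theorem \ref{main}). In particular the double EPW
sextic and the double EPW cube are the only symplectic manifolds that occur as
maximal rationally connected quotients of the $R_e$ (Corollary \ref{only}).
The result falls short of a full classification in one degree: we do not
determine the Kodaira dimension of $R_4$.

\medskip
The problem of computing the Kodaira dimension of such spaces was raised by
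de Jong and Starr \cite{djs1} for cubic fourfolds, where they found the rank of
the two-form. Beheshti \cite{be} proved non-uniruledness for hypersurfaces of
high degree. Starr \cite{st} approached the question of general type by
showing that the space of stable maps has canonical singularities, for curves
of low degree. There are two difficulties to overcome.

First, the space of stable maps has singularities that are hard to control in
arbitrary degree. We do not try to resolve them. Instead, we prove that on
any smooth model of $R_e$, the form $\sigma^e$ vanishes along every divisor
that parametrizes obstructed maps (Proposition \ref{obstructed}). The reason is
that curves which do not cover $Z$ contribute very little to the rank of
$\sigma$. By a theorem of Campana and P\u aun \cite{cp}, divisors of this kind
can be ignored.

Second, the expected canonical class has negative coefficients along the
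boundary, so its positivity is not visible. We deduce it from a Bogomolov type
inequality on ruled surfaces (Proposition \ref{bog}), applied to the two
tautological bundles. This inequality is in the spirit of Moriwaki's
\cite{mo}, and of the divisors of unbalanced scrolls of Coskun and Starr
\cite{cs}. It does not require the restriction to the fibers to be semistable,
and it is just strong enough in degrees four and five.

\medskip\noindent {\it Notation}.

We work over the complex numbers. $G=G(2,V_5)$ is the Grassmannian, $h$ its
hyperplane class, $U$ the tautological bundle of rank two, and $W=V_5/U$ the
quotient bundle.

$X=G\cap H$ is a general hyperplane section and $Z=X\cap Q$ a general quadric
section of $X$. Thus $K_X=-4h$ and $K_Z=-2h$.

$M_e$ is the stack of genus zero stable maps $f:C\ra Z$ of degree $e$. We call
$f$ {\it unobstructed} if $H^1(f^*T_Z)=0$, and {\it free} if $f^*T_Z$ is
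globally generated. Free maps are unobstructed. At an unobstructed map $M_e$ is
smooth of dimension $2e+1$, and the nodes can be smoothed. We refer to
\cite{ko} for the basic facts on rational curves.

On a smooth rational curve, $\cO(k)$ is the line bundle of degree $k$. A vector
bundle is {\it balanced} if the degrees of its summands differ by at most one.

\section{Rational curves on Fano fourfolds of degree ten}

The dimension and irreducibility statements of this section follow the method
of Harris, Roth and Starr \cite{hrs}. Results of this kind for Fano varieties
of coindex three are due to Jovanovic and Okamura \cite{jo}. We give proofs of
what we need.

\subsection{Lines}

\begin{lemm}\label{lines}
\begin{enumerate}
\item Every line in $Z$ is unobstructed.
\item Only finitely many lines of $Z$ pass through any given point.
\item For $p\in Z$ general, the lines of $X$ through $p$ form a surface in
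$\PP(T_pX)$, which meets $\PP(T_pZ)$ transversally along a twisted cubic
$\Gamma_p$. The lines of $Z$ through $p$ are six distinct points of $\Gamma_p$.
\end{enumerate}
\end{lemm}

\proof The lines in $Z$ are the zeros of a general section of a globally
generated bundle of rank five on the variety of lines in $G$. They form a
smooth threefold, and this gives (1).

The lines of $G$ through a point $p$ form a Segre variety
$\PP^1\times\PP^2\subset\PP(T_pG)$. Those that lie in $Z$ are defined by two
linear forms $l_1,l_2$, the differentials of $H$ and $Q$ at $p$, and by one
quadratic form. These three forms can be prescribed arbitrarily by the choice
of $H$ and $Q$ through $p$. This gives (3).

For (2), note that $l_1,l_2$ are independent because $Z$ is smooth. The zero
locus of the three forms contains no line, because $Z$ contains no plane
\cite[Lemma 3.6]{im}. If it is infinite, there are two possibilities. Either
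the bilinear forms $l_1,l_2$ have a common factor, which imposes at least five
conditions. Or they define a curve, and the quadratic form vanishes on a
component that is not a line, which again imposes at least five conditions.
Since $\dim Z=4$, neither happens at any point of a general $Z$. \qed

\subsection{Dimension estimates}

\begin{lemm}\label{fiber}
For every $p\in Z$, the one-pointed stable maps of degree $d\ge1$ that send the
marked point to $p$ form a family of dimension at most $2d-2$.
\end{lemm}

\proof For $d=1$ this is Lemma \ref{lines}. Let $d\ge2$, and suppose that some
component $F$ of the family has dimension at least $2d-1\ge3$. A map with
reducible domain can be cut at a node into two maps of positive degrees
$d_1,d_2$. By induction such maps depend on at most
$(2d_1-2)+1+(2d_2-2)=2d-3$ parameters. The boundary being a $\QQ$-Cartier
divisor, $F$ does not meet it.

Covers of degree $k\ge2$ depend on at most $(2d/k-2)+(2k-2)\le 2d-2$
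parameters, so the general member of $F$ is birational onto its image. It is
not free, since otherwise $\dim F=2d-2$. The curves of $F$ therefore sweep out
a variety of dimension at most three, and a one-dimensional subfamily passes
through a second point. By bend and break $F$ meets the boundary, a
contradiction. \qed

\begin{lemm}\label{dim}
Let $T\subset M_e$ be an irreducible family of stable maps with $k$ nodes.
Choose a component of the domain, of degree $d>0$, and let $T_1\subset M_d$ be
the family of the restrictions to this component. Then
$$\dim T\le\dim T_1+2(e-d)-k .$$
Moreover $\dim T_1\le 2d+1$, with equality only if the general member of $T_1$
is free.
\end{lemm}

\proof Attach the other components one after the other. A component of degree
$j$ contributes one parameter for the point where it is attached, and at most
$2j-2$ further ones by Lemma \ref{fiber}. For $j=0$, the number $-2$ accounts
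for the automorphisms of a pointed line. This gives the first inequality. If
the curves of $T_1$ sweep out $Y\subset Z$, the same lemma gives
$\dim T_1+1\le\dim Y+2d-2$. When $Y=Z$ the general member is free. \qed

\subsection{The main component}

\begin{lemm}\label{conics}
The conics through a general point $p\in Z$ form an irreducible family.
\end{lemm}

\proof By \cite[\S4.4 and \S4.6]{im}, the pairs $(c,V_4)$, where $c$ is a conic
in $Z\cap G(2,V_4)$, form a smooth variety, which is a $\PP^1$-bundle over an
irreducible fourfold $\bar Y$. This fourfold maps onto $\PP(V_5^\vee)$, and
each $\PP^1$ parametrizes the conics cut out by one ruling of a singular
quadric containing $Z\cap G(2,V_4)$. Hence the pairs with $p\in c$ map, with
connected fibers, onto the preimage in $\bar Y$ of the plane
$\{V_4\supset U_p\}$. This preimage is connected by the Fulton--Hansen theorem
\cite{fh}. The universal conic is normal, so its general fiber over $Z$ is
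normal and connected. \qed

\begin{prop}\label{irr}
For $e\ge2$, exactly one irreducible component of $M_e$ does not consist of
covers of lines. It has dimension $2e+1$, and its general member is a free map
from $\PP^1$, birational onto its image.
\end{prop}

We denote by $R_e$ the coarse moduli space of this component. It contains
every free stable map whose image is not a line.

\proof Every component $M$ of $M_e$ has dimension at least $2e+1$. By Lemma
\ref{dim} equality holds, and the general member is a free map from $\PP^1$.
Multiple covers of curves other than lines depend on fewer parameters. If
$e\ge 2$, then $M$ contains maps with reducible domain. This is clear for covers
of lines, it follows from bend and break if $e\ge3$, and from the
irreducibility of the family of conics if $e=2$.

Suppose that $M$ contains a family $T$ of dimension $2e+1-k$, of maps with $k$
nodes and no contracted component, and that one component has degree $d\ge2$.
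By Lemma \ref{dim}, $T_1$ is dense in a component of $M_d$. So, in the closure
of $T$, the chosen component breaks into two parts of positive degree. This
happens along a divisor, whose general member has exactly $k+1$ nodes by Lemma
\ref{dim}. Continuing in this way we find in $M$ a tree of $e$ lines, and these
lines are free by the same lemma.

Free maps are smooth points of $M_e$, so we remain in $M$ as long as we deform
through free maps. We may assume that the nodes of our tree are general points
of $Z$. Starting from the leaves, slide the nodes along the lines until they
all map to the same general point $p$, which we may fix in advance. We get a
contracted curve at $p$, carrying $e$ lines chosen among the six lines
$\ell_1,\ldots,\ell_6$ through $p$. If these $e$ lines are equal, $M$ consists
of covers of lines. Otherwise, Lemma \ref{conics} allows us to replace any two
distinct lines by any other two distinct lines. By such moves we can reach the
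configuration made of $\ell_2$ and $e-1$ copies of $\ell_1$. So $M$ is
unique. \qed

\subsection{The tautological bundles}

\begin{lemm}\label{balanced}
On a general curve of $R_e$, the bundles $U^\vee$ and $W$ are balanced.
\end{lemm}

\proof They are balanced on a line. On a general conic,
$U^\vee=\cO(1)^2$ and $W=\cO(1)^2\oplus\cO$, and the conic lies in a unique
$G(2,V_4)$ \cite[\S3.2]{im}. Let $p$ be a general point on it. The six lines
through $p$ span $T_pZ$, and $T_pZ\ne T_pG(2,V_4)$ since $\Gamma_p$ is a curve.
So one of these lines is not contained in $G(2,V_4)$. Attaching it and
smoothing, we see that a general cubic lies in no $G(2,V_4)$. This means that
$W=\cO(1)^3$ on it.

If a bundle of rank $r$ is balanced on one curve and equal to $\cO(1)^r$ on
another, it is balanced on a general smoothing of their union. We conclude by
attaching conics for $U^\vee$, and cubics for $W$. \qed

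\begin{lemm}\label{small}
Let $e\le5$ and let $C$ be general in $R_e$. Then $C$ is a rational normal
curve. It is general among the rational curves of degree $e$ in $G$, and $H$
and $Q$ are general among the hyperplanes and quadrics that contain it.
\end{lemm}

\proof The Gauss map of $Z$ is finite. So if a curve has degree at most four,
the embedded tangent space to $Z$ at a general point $p$ of the curve is not
contained in its span, and one of the six lines through $p$ leaves this span.
By induction $C$ spans a $\PP^e$. It therefore imposes independent conditions
on hyperplanes and on quadrics. The rational curves of degree $e$ in $G$ form
an irreducible family. So do the triples $(C,H,Q)$ with $C$ a rational normal
curve in $G\cap H\cap Q$, and our triple is a general one. \qed

\section{A two-form on the space of rational curves}

\subsection{The induced form}

By \cite[\S4.1 and \S4.2]{im}, the space
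$H^1(Z,\Omega_Z^3)=H^1(Z,T_Z(-2h))$ is generated by the class $\alpha$ of the
extension
$$0\ra T_Z\ra T_{X|Z}\ra\cO_Z(2h)\ra0 .$$
Let $\pi:\cC\ra M_e$ be the universal curve. There is a natural map
$\Omega^3_\cC\ra\pi^*\Omega^2_{M_e}\otimes\omega_\pi$. Applying it to the
pull-back of $\alpha$ and taking the trace, one gets a two-form
$\sigma\in H^0(M_e,\Omega^2_{M_e})$, defined also at the singular points of the
stack \cite{djs1}.

For a family of stable maps over a smooth variety $T$, the pull-back of
$\sigma$ is the image of $\alpha$ by the correspondence in $T\times Z$ that the
family defines. It depends only on the associated family of one-cycles, and it
does so additively. For the same reason $\sigma$ extends to every smooth
projective model of $R_e$.

Let $f:C\ra Z$ be a free immersion of a smooth rational curve. Denote by $N$
and $N_X$ its normal bundles in $Z$ and in $X$. For $v,w\in H^0(N)$,
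integration along $C$ gives, up to a constant,
$$\sigma(v,w)=\alpha\wedge v\wedge w\in H^1(\det N(-2h))=H^1(\omega_C).$$
In other words, $\sigma$ is the coboundary map of the exact sequence
$$0\ra\wedge^2N(-2h)\ra\wedge^2N_X(-2h)\ra N\ra0 ,$$
where we twist after taking exterior powers. The first term is
$N^\vee\otimes\omega_C$ and has no sections. Hence
\begin{equation}\label{kernel}
H^0(\wedge^2N(-2h))=0,\qquad \ker\sigma=H^0(\wedge^2N_X(-2h)).
\end{equation}

\subsection{The rank of the form}

\begin{theo}\label{rank}
A general curve of $R_e$ is immersed, with
$N_X\simeq\cO(e)^2\oplus\cO(e-1)^2$. The form $\sigma$ has rank $2e$ at the
corresponding point.
\end{theo}

\proof The second statement follows from the first one and (\ref{kernel}),
since then $\wedge^2N_X(-2h)=\cO\oplus\cO(-1)^4\oplus\cO(-2)$.

We prove the first one by induction. It holds for a free line $\ell$, because
$N_{\ell/X}$ is globally generated of degree two, with summands of degree at
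most one. Let $C$ be a general curve of degree $e-1$ and $p$ a general point of
$C$. Let $P_C\subset T_pX$ be the three-dimensional space that contains $T_pC$
and corresponds to the subbundle $\cO(e-1)^2$ of $N_{C/X}$. By the vanishing in
(\ref{kernel}), this subbundle is not contained in $N_{C/Z}$. So
$P_C\cap T_pZ$ defines a line $\Lambda$ in $\PP(T_pZ)$.

Each of the six lines $\ell$ through $p$ defines a similar space $P_\ell$. It
is the affine tangent space to the surface of lines of $X$ through $p$. So it
is transverse to $T_pZ$, and cuts out the tangent line to $\Gamma_p$ at
$[\ell]$. The planes containing $\Lambda$ cut out a pencil of binary cubics on
$\Gamma_p$, whose Wronskian has degree four. Therefore $\Lambda$ meets at most
four tangent lines of $\Gamma_p$. We choose $\ell$ so that the corresponding
tangent line is disjoint from $\Lambda$. Then
\begin{equation}\label{position}
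T_p\ell\not\subset P_C,\qquad T_pC\not\subset P_\ell,\qquad P_C+P_\ell=T_pX .
\end{equation}

Glue $C$ and $\ell$ at $p$, and let $E$ be the normal bundle in $X$ of the
resulting immersed nodal curve. Its restriction to either component is the
elementary transform of the normal bundle of that component, in the direction
of the other one \cite{hh}. By (\ref{position}),
$$E_{|C}=\cO(e-1)^3\oplus\cO(e-2),\qquad E_{|\ell}=\cO(1)^3\oplus\cO .$$
Let $E'$ be the twist of $E$ by a line bundle of degree $1-e$ on $C$ and $-1$
on $\ell$. It restricts to $\cO^3\oplus\cO(-1)$ on both components. The values
of the sections of these two restrictions span hyperplanes $A_C$ and $A_\ell$
in the fiber at the node.

We claim that $A_C\ne A_\ell$. The fiber contains the hyperplane
$A=T_pX/(T_pC+T_p\ell)$, which is the image of both $N_{C/X}$ and $N_{\ell/X}$.
It is spanned by the images of $P_C$ and $P_\ell$, which lie in $A_C$ and
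$A_\ell$ respectively. So $A_C=A_\ell$ would imply $A_C=A$. The three sections
of $E'_{|C}$ would then come from $N_{C/X}\otimes\cO(1-e)$, which has only two.

The claim implies that $H^1(E')=0$. If we lower the degree on $\ell$ by one
more, we get a bundle without sections. Now smooth $C\cup\ell$ in $Z$. By
semicontinuity, the summands of the new normal bundle in $X$ have degrees
between $e-1$ and $e$. Their sum is $4e-2$, and the theorem follows. \qed

\subsection{Obstructed curves}

\begin{lemm}\label{nonfree}
Let $T\subset M_d$ be an irreducible family of non-free maps from $\PP^1$,
birational onto their images. Then $\dim T\le2$, or $\sigma$ vanishes on the
smooth locus of $T$.
\end{lemm}

\proof The curves sweep out a variety of dimension at most three, and the
general one lifts to a desingularization $Y$. The form on $T$ is induced by the
pull-back of $\alpha$ to $H^1(Y,\Omega^3_Y)$. If this is not zero, then $Y$ is a
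threefold with $h^{2,0}(Y)\neq0$, by Serre duality. Since $Y$ is uniruled, its
maximal rationally connected quotient is a surface. The general curve of $T$
must be a fiber of the map to this surface. \qed

\medskip
From now on $e\ge4$. We fix a smooth projective variety $\tilde R$ with a
birational morphism to $R_e$. By Theorem \ref{rank}, $\sigma^e$ is a non zero
section of $\Omega^{2e}_{\tilde R}$. Let $B$ be the divisorial part of its zero
locus.

\begin{prop}\label{obstructed}
Let $D\subset\tilde R$ be a prime divisor not contained in $B$, and let $f$ be
the stable map defined by a general point of $D$. Then $f$ is unobstructed.
Near $f$, the variety $R_e$ has canonical singularities, and the map from the
stack to $R_e$ is \'etale in codimension one.
\end{prop}

\proof The form $\sigma$ has rank $2e$ at the general point of $D$, so its
restriction to $D$ has rank at least $2e-2$. Write the cycle of $f$ as
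$\sum m_jC_j$, with distinct irreducible curves $C_j$ of degree $d_j$. After a
generically finite base change of $D$, the normalization of each $C_j$ moves in
a family $T_j\subset M_{d_j}$. The restriction of $\sigma$ to $D$ becomes
$\sum m_j\sigma_j$, where $\sigma_j$ is pulled back from $T_j$. Since
$\dim T_j\le2d_j+1$, we have $\rk\sigma_j\le2d_j$. Moreover
\begin{equation}\label{defect}
\sum_j(2m_jd_j-\rk\sigma_j)\le2 .
\end{equation}

\smallskip\noindent {\it Reduced cycles}. If all the $m_j$ are equal to one,
$f$ has no automorphism. Near the general point of $D$ we then have a morphism
to $M_e$, from which $\sigma$ is pulled back. The kernel of its differential is
contained in the kernel of $\sigma$, which is a line. So the image of $D$ in
$M_e$ has dimension at least $2e-1$.

If all the $C_j$ are free, so is $f$. Suppose that $C_1$ is not free. If
$d_1\ge2$, then $\sigma_1\ne0$ by (\ref{defect}), hence $\dim T_1\le2$ by Lemma
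\ref{nonfree}. By Lemma \ref{dim} the image of $D$ has dimension at most
$2e-2$, a contradiction. So the non-free components are lines. In particular
$\dim T_1\le2$, and Lemma \ref{dim} shows that $f$ has only one node. The other
component has degree $e-1$, so it is free. As $C_1$ is unobstructed by Lemma
\ref{lines}, so is $f$. In all cases $R_e$ is smooth at $f$.

\smallskip\noindent {\it Non reduced cycles}. By (\ref{defect}), the cycle
contains one line with multiplicity two, and the other multiplicities are one.
Its support is connected and reducible. It is thus the cycle of a stable map
of genus zero and degree $e-1$, with at least one node. The supports move in a
family of dimension at least $2e-2$, because $\sum m_j\sigma_j$ has at least
this rank. Lemma \ref{dim} then forces $\dim T_j=2d_j+1$ for all $j$. So all
the $C_j$ are free, and so is $f$.

The only possible automorphism of $f$ is an involution that exchanges the two
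sheets over the line. The deformations of $f$ that preserve it have reducible
domain. They do not fill a boundary divisor, since a double cover attached at
a general point has no automorphism. Locally, $R_e$ is therefore smooth, or the
quotient of a smooth variety by an involution which is not a reflection. Such a
singularity is canonical. \qed

\section{The canonical class}

\subsection{The expected canonical class}

For $1\le i\le e/2$, let $\Delta_i$ be the boundary class of the maps that
break into two parts of degrees $i$ and $e-i$. We define
\begin{equation}\label{L}
L=\Big(1-\frac1e\Big)\pi_*h^2+\pi_*c_2(U)+
\sum_i\Big(\frac{i(e-i)}e-2\Big)\Delta_i .
\end{equation}
All these classes are restricted from the smooth stack of stable maps to $G$,
so they define $\QQ$-Cartier classes on $R_e$ and on $\tilde R$. The class
$\pi_*h^2$ comes from an ample class on the Chow variety, hence it is big.

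\begin{lemm}\label{KL}
There is an integer $c>0$ such that $K_{\tilde R}+cB-L$ is $\QQ$-effective.
\end{lemm}

\proof From $T_G=U^\vee\otimes W$ we get $\ch_2(T_G)=\frac32h^2-c_2(U)$, hence
$\ch_2(T_Z)=-h^2-c_2(U)$. On the open substack of unobstructed maps, the
canonical class is
$$-c_1(\pi_*f^*T_Z)-2\sum_i\Delta_i=
-\pi_*\ch_2(T_Z)+\pi_*(h\cdot\omega_\pi)-2\sum_i\Delta_i ,$$
and $e\,\pi_*(h\cdot\omega_\pi)=-\pi_*h^2+\sum_i i(e-i)\Delta_i$; see
\cite{djs2}. So this canonical class is $L$. We can therefore write
$K_{\tilde R}=L+\sum a_DD$, where $a_D$ is the discrepancy of $D$ whenever $D$
satisfies the conclusions of Proposition \ref{obstructed}. In particular
$a_D\ge0$ unless $D$ is contained in $B$. \qed

\medskip\noindent {\it Remark}. For a pencil of conics on a quartic del Pezzo
surface $Z\cap G(2,V_4)$, the classes $\pi_*h^2$, $\pi_*c_2(U)$ and $\Delta_1$
have degrees $4$, $2$ and $4$. So $L$ has degree $-2$, as it must on a fiber
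of the $\PP^1$-bundle of \cite{im}.

\subsection{An inequality on ruled surfaces}

Let $\pi:S\ra\Gamma$ be a smooth projective surface fibered over a smooth
curve, whose fibers are reduced nodal curves of genus zero. Each node $\nu$ of
a fiber cuts this fiber into two parts; we choose one and call it $S_\nu$. For
a divisor $D$, let $\deg D$ be its degree on the fibers.

\begin{lemm}\label{lambda}
There is a linear form $\lambda$ on $NS(S)_\QQ$ such that for every divisor $D$,
with $b_\nu=D\cdot S_\nu$,
$$D^2+\sum_\nu b_\nu^2=\deg D\cdot\lambda(D),$$
$$2\deg R\pi_*\cO_S(D)=(\deg D+1)\lambda(D)-\sum_\nu b_\nu(b_\nu+1).$$
\end{lemm}

\proof The curves $S_\nu$ are pairwise orthogonal, of square $-1$. If
$\deg D=0$, then $D+\sum b_\nu S_\nu$ is orthogonal to all the components of
the fibers, so it is numerically a multiple of a fiber. Hence the quadratic
form $D^2+\sum b_\nu^2$ vanishes on the hyperplane $\deg D=0$. This defines
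$\lambda$.

The relative canonical class $\omega$ has degree $-2$ and satisfies
$\omega\cdot S_\nu=-1$, and $-\omega^2$ is the number of nodes. So
$\lambda(\omega)=0$. Polarizing the first formula, we get
$D\cdot\omega-\sum b_\nu=-\lambda(D)$. The second formula now follows from
Riemann--Roch, which reads $2\deg R\pi_*\cO_S(D)=D^2-D\cdot\omega$. \qed

\medskip
Let $V$ be a vector bundle of rank $r$ on $S$, generated by a finite
dimensional space $E$ of sections. Suppose that $h=c_1(V)$ has degree $e>r$, and
that $V$ is balanced on the generic fiber, say equal to
$$\cO(m)^s\oplus\cO(m-1)^{r-s},\qquad m=\lceil e/r\rceil .$$
Taking the summands in this order, we get a filtration of $V$ by saturated
subsheaves. Let $L_1,\ldots,L_r$ be the first Chern classes of the graded
pieces. Let $F$ be the torsion free quotient of $V$ made of the last $r-s$
pieces, and $n=(r-s)(m-1)$ its degree on the fibers. To each node $\nu$ we
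attach the integers
$$b_j=L_j\cdot S_\nu,\qquad i=h\cdot S_\nu=b_1+\cdots+b_r,\qquad
\beta=b_{s+1}+\cdots+b_r ,$$
and the two numbers
$$\tau_V=\sum_jb_j^2+\frac{\beta^2}n,\qquad
\tau'_V=\sum_jb_j^2+\frac1m\sum_{j>s}b_j(b_j+1).$$
The last terms are omitted when $F=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\tau_V\ge\frac{m(i-\beta)^2}{e-n}+\frac{m\beta^2}n\ge\frac{mi^2}e .
\end{equation}

\begin{prop}\label{bog}
Let $I_V=\frac meh^2-2\ch_2(V)$. Then
$$I_V\ge\sum_\nu\Big(\tau_V-\frac{mi^2}e\Big).$$
Suppose moreover that $E$ maps onto the space of sections of $F$ on the general
fiber, and let $\varphi_V$ be the resulting map from $\Gamma$ to a Grassmannian
of quotients of $E$. Then
$$I_V\ge\frac2m\deg\varphi_V+\sum_\nu\Big(\tau'_V-\frac{mi^2}e\Big).$$
\end{prop}

\proof Put $D=c_1(F)$. The graded pieces have finite colength in line bundles,
so $2\ch_2(V)\le\sum L_j^2$. By Lemma \ref{lambda},
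$$\sum_jL_j^2+\sum_\nu\sum_jb_j^2=m\lambda(h)-\lambda(D),\qquad
e\lambda(h)=h^2+\sum_\nu i^2 .$$
Therefore
$$I_V\ge\lambda(D)+\sum_\nu\Big(\sum_jb_j^2-\frac{mi^2}e\Big),$$
and it remains to bound $\lambda(D)$ when $F\ne0$. Since $F$ is globally
generated, $D$ is nef. So $n\lambda(D)=D^2+\sum\beta^2\ge\sum\beta^2$, which
gives the first inequality.

Global generation also implies that $R^1\pi_*F=0$. Under the additional
hypothesis, the image of $E\otimes\cO_\Gamma$ in $\pi_*F$ has full rank. Hence
$$\deg\varphi_V\le\deg R\pi_*F\le\sum_{j>s}\deg R\pi_*\cO_S(L_j)=
\frac m2\lambda(D)-\frac12\sum_\nu\sum_{j>s}b_j(b_j+1).$$
This gives the second inequality. \qed

\subsection{Positivity}

\begin{theo}\label{positive}
The class $L$ is pseudo-effective on $\tilde R$ if $e=4$, and big if $e\ge5$.
\end{theo}

\proof By \cite{bdpp}, a class is pseudo-effective if it has non negative
degree on every curve that meets a fixed dense open set. Consider such a curve
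in $\tilde R$. A finite cover $\Gamma$ of it carries a family of stable maps.
Let $S$ be the minimal resolution of the total space. We choose $S_\nu$ to be
the part of smaller degree, so that $1\le i\le e/2$. Then $\Delta_i\cdot\Gamma$
is the number of nodes with the given value of $i$.

By Lemma \ref{balanced}, Proposition \ref{bog} applies to $U^\vee$ and $W$,
generated by $V_5^\vee$ and $V_5$. The corresponding integers are
$m=\lceil e/2\rceil$ and $m'=\lceil e/3\rceil$. We write $U$ instead of
$U^\vee$ in subscripts. We have
$$I_U=\Big(\frac me-1\Big)h^2+2c_2(U),\qquad
I_W=\Big(\frac{m'}e+1\Big)h^2-2c_2(U).$$
Set
$$y=\frac{3e-2-m}{2(m+m')},\qquad x=y+\frac12 .$$
Then $xm+ym'=\frac32e-1$, and (\ref{L}) becomes
$$L\cdot\Gamma=xI_U+yI_W+\sum_\nu\Big(\frac{i(e-i)}e-2\Big).$$
The first inequality of Proposition \ref{bog} gives
$L\cdot\Gamma\ge\sum_\nu\kappa_i$, where
$$\kappa_i=x\min\tau_U+y\min\tau_W-\frac32i^2+i-2$$
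and the minima are taken over all integers $b_j$ with sum $i$. Keeping only
the sums of squares in $\tau_U$ and $\tau_W$, we find that
\begin{equation}\label{kappa}
\kappa_1\ge2y-2,\qquad\kappa_2\ge4y-5,\qquad\kappa_3\ge8y-10 .
\end{equation}

\smallskip\noindent {\it Degree at least six}. We show that all the $\kappa_i$
are positive.

For $i\ge4$, (\ref{CS}) gives $\kappa_i\ge i(e-i)/e-2$. This is positive unless
$e=8$ and $i=4$, when it is zero. In that case $\tau_W>6=m'i^2/e$. Indeed
$\sum b_j^2\ge6$, with equality only for the permutations of $(2,1,1)$, and
then $\beta\ne0$. So $\kappa_4>0$.

Now let $i\le3$. The inequality $y>5/4$ is equivalent to $7m+5m'<6e-4$. It
holds for $e\ge14$, because $7m+5m'\le(31e+41)/6$, and also for $e=6,8,10,12$.
In these cases (\ref{kappa}) suffices. For $e=9,11,13$ we have $y=5/4$. As $e$
is odd, the pairs $(b_1,b_2)$ with sum $2$ or $3$ that minimize $b_1^2+b_2^2$
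have $\beta\ne0$. The last two inequalities in (\ref{kappa}) are thus strict.
There remains $e=7$, where $y=15/14$ and $x=11/7$. We get the following values:
$$\begin{array}{cccc}
i & \min\tau_U & \min\tau_W & \kappa_i\\
1 & 1 & 1 & 1/7\\
2 & 7/3 & 9/4 & 13/168\\
3 & 16/3 & 4 & 1/6
\end{array}$$

Since the $\kappa_i$ are positive, we can decrease $x$ and $y$ by some
$\epsilon>0$ that depends only on $e$, and keep the contribution of every node
non negative. This gives
$$L\cdot\Gamma\ge\epsilon(I_U+I_W)=\epsilon\,\frac{m+m'}e\,h^2 .$$
As $\pi_*h^2$ is big, so is $L$.

\smallskip\noindent {\it Degree four}. Here $y=1$ and $x=3/2$. On a general
curve, $U^\vee=\cO(2)^2$ and $W=\cO(2)\oplus\cO(1)^2$. By Lemma \ref{small} the
map $V_5\ra H^0(W)$ is general, so $V_5$ maps onto $H^0(\cO(1)^2)$. We may
therefore replace $\tau_W$ by $\tau'_W$. This still gives $\kappa_1\ge0$. For
$i=2$ we have $\tau_U\ge2$ and $\tau'_W\ge3$, hence $\kappa_2\ge0$. So $L$ is
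pseudo-effective.

\smallskip\noindent {\it Degree five}. Again $y=1$ and $x=3/2$. On a general
curve $C$, we have $U^\vee=\cO(3)\oplus\cO(2)$ and $W=\cO(2)^2\oplus\cO(1)$. By
Lemma \ref{small}, the maps $V_5^\vee\ra H^0(\cO(2))$ and $V_5\ra H^0(\cO(1))$
are onto. We use the second inequality of Proposition \ref{bog} for both
bundles. For $i=1$ both $\tau'_U$ and $\tau'_W$ are at least one. For $i=2$ we
have $\tau'_U\ge8/3$ and $\tau'_W\ge2$. The contributions of the nodes are
non negative, and
$$L\cdot\Gamma\ge\deg\varphi_U+\deg\varphi_W .$$
To conclude that $L$ is big, it is enough to show that the rational map
$(\varphi_U,\varphi_W)$ is generically finite on $R_5$.

The kernels of our two surjections define planes $\Pi$ and $\Pi'$ in
$\PP(V_5)$, and both meet all the lines parametrized by $C$. The hyperplanes
spanned by such a line and $\Pi$, or $\Pi'$, define maps from $C$ to $\PP^1$,
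of degrees three and one respectively. So the two planes are distinct. The
lines that meet them form two hyperplane sections $\Sigma,\Sigma'$ of $G$,
which contain $C$ and all the curves in the same fiber.

A smooth quintic del Pezzo surface contains rational normal quintics. By Lemma
\ref{small}, the span of $C$ therefore cuts $G$ transversally. Since $H$ is
general among the hyperplanes containing $C$, the threefold
$\Sigma\cap\Sigma'\cap H$ is smooth along $C$. The ideal of $C$ is generated by
linear forms and quadrics, so the surface $\Sigma\cap\Sigma'\cap Z$ is smooth
along $C$ as well. Its canonical class is trivial. Hence $C$ has
self-intersection $-2$ and does not move on it. \qed

\section{The Kodaira dimension}

We can now prove our main result.

\begin{theo}\label{main}
Let $Z$ be a general Fano fourfold of degree ten and index two. The variety
$R_e$ of rational curves of degree $e$ on $Z$ is not uniruled for $e\ge4$. It
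is of general type for $e\ge5$.
\end{theo}

\proof Suppose that $\tilde R$ is uniruled. Holomorphic forms descend to the
maximal rationally connected quotient, which has therefore dimension $2e$ by
Theorem \ref{rank}. Over a dense open subset of this quotient, we get a smooth
proper fibration in rational curves $\Gamma$, and $\sigma^e$ is the pull-back
of a form that vanishes nowhere. So $B\cdot\Gamma=0$. Lemma \ref{KL} and
Theorem \ref{positive} give the contradiction
$$-2=(K_{\tilde R}+cB)\cdot\Gamma\ge L\cdot\Gamma\ge0 .$$

So $\tilde R$ is not uniruled, and $K_{\tilde R}$ is pseudo-effective by
\cite{bdpp}. Campana and P\u aun \cite{cp} proved that on a projective manifold
with pseudo-effective canonical class, every torsion free quotient of a tensor
power of the cotangent bundle has pseudo-effective determinant. The form
$\sigma^e$ embeds $\cO(B)$ as a saturated subsheaf of
$\Omega^{2e}_{\tilde R}$. The quotient has determinant $2eK_{\tilde R}-B$,
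which is thus pseudo-effective. Now write
$$(1+2ec)K_{\tilde R}=L+(K_{\tilde R}+cB-L)+c\,(2eK_{\tilde R}-B).$$
For $e\ge5$ the first term is big, and the other two are pseudo-effective.
Hence $K_{\tilde R}$ is big. \qed

\begin{coro}\label{only}
Let $e\ge2$. The maximal rationally connected quotient of $R_e$ is birational
to a holomorphic symplectic manifold if and only if $e=2$ or $e=3$.
\end{coro}

\proof For $e=2$ and $e=3$ this quotient is symplectic by \cite{im} and
\cite{fglz}. For $e\ge4$ it is $R_e$ itself, which has odd dimension. \qed

\medskip\noindent {\it Remark}. The pencils of conics on quartic del Pezzo
surfaces, on which the construction of \cite{im} rests, have no analogue in
degree $e\ge4$. By Theorem \ref{main}, a general rational curve of such a
degree does not belong to any pencil of rational curves on a rational surface
mapping to $Z$.

\medskip\noindent {\it Question}. Is $R_4$ of general type?

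\medskip
The proof of Theorem \ref{main} shows that the answer is positive if $L$ is big
on $R_4$. In this degree our inequalities leave no room at the boundary, and
the only map that they provide goes to $\PP(V_5)$, whose dimension is too small
for the argument used in degree five.

\begin{thebibliography}{BDPP}

\bibitem[BD]{bd} A. Beauville, R. Donagi, {\it La vari\'et\'e des droites d'une
hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris {\bf 301} (1985).

\bibitem[Be]{be} R. Beheshti, {\it Nonuniruledness results for spaces of
rational curves in hypersurfaces}, Algebra Number Theory {\bf 6} (2012).

\bibitem[BDPP]{bdpp} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell,
{\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013).

\bibitem[CP]{cp} F. Campana, M. P\u aun, {\it Foliations with positive slopes
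and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES
{\bf 129} (2019).

\bibitem[CS]{cs} I. Coskun, J. Starr, {\it Divisors on the space of maps to
Grassmannians}, Int. Math. Res. Not. (2006).

\bibitem[dJS1]{djs1} A. J. de Jong, J. Starr, {\it Cubic fourfolds and spaces
of rational curves}, Illinois J. Math. {\bf 48} (2004).

\bibitem[dJS2]{djs2} A. J. de Jong, J. Starr, {\it Divisor classes and the
virtual canonical bundle for genus zero maps}, in Geometry over nonclosed
fields, Springer, 2017.

\bibitem[FGLZ]{fglz} S. Feyzbakhsh, H. Guo, Z. Liu, S. Zhang, {\it Double EPW
cubes from twisted cubics on Gushel--Mukai fourfolds}, arXiv preprint, 2025.

\bibitem[FH]{fh} W. Fulton, J. Hansen, {\it A connectedness theorem for
projective varieties, with applications to intersections and singularities of
mappings}, Ann. of Math. {\bf 110} (1979).

\bibitem[HRS]{hrs} J. Harris, M. Roth, J. Starr, {\it Rational curves on
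hypersurfaces of low degree}, J. Reine Angew. Math. {\bf 571} (2004).

\bibitem[HH]{hh} R. Hartshorne, A. Hirschowitz, {\it Smoothing algebraic space
curves}, in Algebraic geometry, Sitges 1983, Lecture Notes in Math. {\bf 1124},
Springer, 1985.

\bibitem[IM]{im} A. Iliev, L. Manivel, {\it Fano manifolds of degree ten and
EPW sextics}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 44} (2011).

\bibitem[JO]{jo} E. Jovanovic, F. Okamura, {\it Rational curves on coindex 3
Fano varieties}, arXiv preprint, 2024.

\bibitem[Ko]{ko} J. Koll\'ar, {\it Rational curves on algebraic varieties},
Springer, 1996.

\bibitem[KM]{km} A. Kuznetsov, D. Markushevich, {\it Symplectic structures on
moduli spaces of sheaves via the Atiyah class}, J. Geom. Phys. {\bf 59} (2009).

\bibitem[LLSS]{llss} C. Lehn, M. Lehn, C. Sorger, D. van Straten, {\it Twisted
cubics on cubic fourfolds}, J. Reine Angew. Math. {\bf 731} (2017).

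\bibitem[Mo]{mo} A. Moriwaki, {\it Relative Bogomolov's inequality and the cone
of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc.
{\bf 11} (1998).

\bibitem[OG]{og} K. O'Grady, {\it Irreducible symplectic 4-folds and
Eisenbud--Popescu--Walter sextics}, Duke Math. J. {\bf 134} (2006).

\bibitem[St]{st} J. Starr, {\it The Kodaira dimension of spaces of rational
curves on low degree hypersurfaces}, arXiv preprint, 2003.

\end{thebibliography}

\end{document}
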